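\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{palatino}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\e}{\varepsilon}
\newcommand{\wt}{\widetilde}

\title[Lefschetz fibrations over the 3-sphere]
{{\large Lefschetz fibrations over the 3-sphere on 5-manifolds with arbitrary fundamental group}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that a closed oriented $5$-manifold admits a Lefschetz fibration over $S^3$ with closed fibers of genus at least two if and only if it is almost contact and its second Betti number is positive. Nothing is assumed about the fundamental group. The critical set can be taken to be a single circle, and the fiber can be taken in any homology class of infinite order on which $w_2$ vanishes. It follows that each of these manifolds carries a foliated Lefschetz fibration over the Reeb foliation. The proof combines a Madsen--Weiss type theorem, framed mapping class groups, and surgery along matching spheres.
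\end{abstract}
\setcounter{section}{-1}

\tableofcontents

\section{\large Introduction}

This article determines which $5$-manifolds are Lefschetz fibered over the $3$-sphere by surfaces of higher genus. Theorem~\ref{precise} gives a sharper form of the answer.
\\

\noindent
{\bf Main Theorem}\quad
{\em A closed connected oriented $5$-manifold $M$ admits a Lefschetz fibration over $S^3$ with closed fibers of genus at least two if and only if $M$ is almost contact and $b_2(M)>0$. In that case there is one whose critical set is a single circle.}
\\

Here a Lefschetz fibration is a submersion away from a link, along which it is modelled on $(s,z,w)\mapsto (s,z^2+w^2)$. A $5$-manifold is almost contact exactly when it is spin$^c$, that is, when $W_3(M)=0$. In dimension four, the theorems of Donaldson \cite{D} and Gompf \cite{GS} tie Lefschetz fibrations to symplectic structures, so their existence is restricted by gauge theory. In dimension five, only the two evident cohomological obstructions remain.
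\\

Lefschetz fibrations over bases of any dimension were studied by Zuddas \cite{Z}. Kasuya, Kodama, Mitsumatsu and Mori \cite{KKMM} obtained genus-one fibrations $S^5\to S^3$ from cusp and simple elliptic singularities. Iwakura \cite{I} showed that the spin$^c$ condition is necessary, and that it is sufficient for simply connected $5$-manifolds. Simply connected $5$-manifolds are classified, whereas in general there is no list to work through. Moreover, the spin$^c$ condition alone turns out not to be sufficient.
\\

\noindent
{\bf Theorem} (Fibrations of Any Genus, Corollary~\ref{anygenus})\quad
{\em If $\pi_1(M)$ is not cyclic, then $M$ admits a Lefschetz fibration over $S^3$ if and only if $M$ is almost contact and $b_2(M)>0$.}
\\

For example, $T^5$ and every spin$^c$ hyperbolic $5$-manifold with $b_2>0$ are Lefschetz fibered over $S^3$, while the connected sum of two copies of $S^1\times S^4$ is not. In view of \cite{I}, the existence problem remains open only when $b_2=0$ and $\pi_1$ is a nontrivial cyclic group. We do not treat that case, and we obtain no estimate of the genus.
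\\

The fibrations in \cite{KKMM} were built to carry out a proposal of Presas, which is to produce leafwise symplectic foliations by pulling back the Reeb foliation. The Main Theorem shows how widely this proposal applies.
\\

\noindent
{\bf Theorem} (Foliated Lefschetz Fibration, Theorem~\ref{foliated})\quad
{\em Every closed almost contact $5$-manifold with $b_2>0$ admits a foliated Lefschetz fibration over the Reeb foliation of $S^3$.}
\\

The proof starts from a fibration on some other manifold and corrects the total space by surgery. A similar use of bordism for Stein fillings is found in \cite{BCS}. The first fibration comes from the extension of the Madsen--Weiss theorem \cite{MW} by Galatius and Randal-Williams \cite{GR}. A band move on the critical link performs surgery on a matching sphere, a notion familiar from symplectic topology (see \cite{AMP}). So the main task is to make all the spheres that have to be surgered into matching spheres.

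The vertical Euler class vanishes on every matching sphere, so we first arrange that this class is pulled back from $M$. We do it by inserting genus along multisections, and this uses $b_2>0$. The same operation then supplies as many spare handles as we wish, without complicating the rest of the fibration. With these handles we break any sphere into local pieces. Each piece is a matching sphere by the theorem of Calderon and Salter \cite{CS} on framed mapping class groups.
\\

In \S 1 we fix definitions and describe two local modifications. In \S 2 we state the theorem precisely and construct a fibration bordant to $M$. The insertion of genus is the subject of \S 3. In \S 4 we produce the matching spheres and finish the proof. The application to foliations is given in \S 5.

\section{\large Lefschetz fibrations and their modifications}

\subsection{Lefschetz fibrations}\label{basic}

\begin{definition}[Lefschetz fibration]
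Let $N$ and $Y$ be compact oriented manifolds of dimensions $k+2$ and $k\geq 2$. A smooth surjection $f\colon N\to Y$ with connected fibers is a Lefschetz fibration if it is injective on its critical set and has the form
$$(s,z,w)\mapsto (s,z^2+w^2),\qquad s\in\R^{k-2},\ z,w\in\C,$$
around each critical point. It is assumed to be a product near the boundary.
\end{definition}

We put no orientation condition on the charts. For $k=2$ this means that critical points of both signs are allowed. For $k=3$ the critical values form a link $L$. In this case the charts can always be chosen positively oriented, and such charts orient $L$. Fibers are closed unless we say otherwise. A path from a regular value to $L$ determines a vanishing cycle and a thimble as usual.

The critical set has codimension four, so $\ker df$ extends to a complex line bundle $T_f$ on $N$. Near a critical point it is trivialized by $z\partial_w-w\partial_z$, which is tangent to the vanishing cycles.

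Let $Y=S^3$ and let $\Sigma$ be a regular fiber. A {\em skeleton} is a union $K$ of $\Sigma$ and finitely many thimbles, at least one for each component of $L$, such that $K\to N$ is $2$-connected. A bridge position of $L$ gives a skeleton. Indeed, over each of the two balls, $f$ is the product of an interval with a Lefschetz fibration over a disk. The first half of $N$ retracts onto the union of $\Sigma$ and a distinguished system of thimbles, and the second half is attached to it by handles of index at least three. In particular, $\pi_1(N)$ is the quotient of $\pi_1(\Sigma)$ by the vanishing cycles.

The first assertion below is \cite[Proposition 3.1]{I}.

\begin{proposition}\label{necessary}
Let $f\colon M\to S^3$ be a Lefschetz fibration of genus $g$ with fiber class $F$. Then $W_3(M)=0$ and $\langle w_2(M),F\rangle=0$. If $g\neq 1$, then $F$ has infinite order. If $b_2(M)=0$, then $\pi_1(M)$ is cyclic.
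\end{proposition}

\begin{proof}
Away from the critical set, $TM\cong T_f\oplus\R^3$. Hence $c_1(T_f)$ lifts $w_2(M)$. Its value on $F$ is $2-2g$, which proves all but the last claim. If $b_2(M)=0$, then $g=1$. There is a critical point, since otherwise $M=T^2\times S^3$. A vanishing cycle cannot bound a disk in the fiber, because $c_1(T_f)$ would have the value $\pm1$ on the union of this disk and the thimble. So $\pi_1(M)$ is a quotient of $\Z^2$ in which a primitive vector is killed.
\end{proof}

\subsection{Fibrations with a map to $M$}

From now on $M$ is a closed connected oriented $5$-manifold with $W_3(M)=0$, and $\pi=\pi_1(M)$. We fix a complex line bundle $E$ on $M$ and a spin structure on $TM\oplus E$. An {\em $M$-manifold} is an oriented manifold $N$ with a map $u\colon N\to M$ and a spin structure on $TN\oplus u^*E$. The identity makes $M$ one of them. Bordism always means bordism of $M$-manifolds unless we say otherwise.

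\begin{definition}[$M$-fibration]
An $M$-fibration is a Lefschetz fibration $f\colon N\to Y$ over a spin manifold, together with a map $u\colon N\to M$, a line bundle $\Lambda$ on $N$, and an isomorphism
$$T_f\cong u^*E\otimes\Lambda^2 .$$
It is {\em balanced} if $\Lambda$ is pulled back from $M$.
\end{definition}

The determinant of $T_f\oplus u^*E$ then has a given square root, so $N$ is an $M$-manifold.

Let $c$ be a simple closed curve in a fiber. A {\em dual} of $c$ is a simple closed curve which meets $c$ transversely in one point and is null-homotopic in $M$. A {\em cap} of $c$ is a null-homotopy of $u|_c$. Along $c$, the cap trivializes $u^*E$ and the tangent vector trivializes $T_f$, so $\Lambda^2$ is trivialized. We call the capped curve {\em even} if this is the square of a trivialization of $\Lambda$.

In the balanced case the cap itself trivializes $T_f|_c$. So the capped curve has an integral {\em winding number}, and it is even when this number is even. A vanishing cycle capped by its thimble then has winding number zero.

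\subsection{Births and band moves}

Let $\dim Y=3$. A {\em matching path} is a path in $Y$ which meets $L$ exactly at its endpoints, together with a family of circles in the fibers over it which agrees with the vanishing cycles near both endpoints. The circles sweep out a {\em matching sphere}. It is embedded if the path is embedded.

\begin{lemma}\label{moves}
\quad
\begin{enumerate}
\item {\rm (Birth)} Let $c$ be an even capped curve in a fiber of an $M$-fibration. There is a bordant $M$-fibration which differs from the given one only over a small ball. It has one more critical circle, whose image is a small unknot, whose vanishing cycle is $c$, and whose thimble gives the chosen cap. If $Y=S^3$, a skeleton remains a skeleton after this thimble is added.
\item {\rm (Band move)} The result of surgery on the matching sphere over an embedded matching path admits a Lefschetz fibration over $Y$. It agrees with the given one outside a thin neighborhood of the path.
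\end{enumerate}
\end{lemma}

\begin{proof}
For a small function $\beta\colon D^3\to\C$ with transverse zeros, the manifold
$$\{(b,z,w)\mid z^2+w^2=\beta(b),\ |z|^2+|w|^2\leq1\}$$
is Lefschetz fibered over $D^3$ by annuli. We take
$$\beta_\tau=\tau-s_1^2\mp s_2^2+ir,\qquad b=(s_1,s_2,r),$$
and let $\tau$ run from $-\e$ to $\e$, cutting off the change near $\partial D^3$. The trace is a Lefschetz fibration over $D^3\times[-\e,\e]$. On the trace we have $\tau=\mathrm{Re}(z^2+w^2)+s_1^2\pm s_2^2$ near the origin, and this is the only critical point of $\tau$.

For the upper sign, $\beta_{-\e}$ has no zeros and describes a neighborhood of $c$. The trace is a $2$-handle attached along $c$. The vertical line bundle is trivialized on the handle by an extension of the tangent vector of $c$. Since $c$ is even, $u$, $\Lambda$ and the isomorphism extend over the handle. The new thimble is homotopic to the core of the handle, and the inclusion of the new manifold in the trace is $3$-connected. This proves (1).

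For the lower sign, $\beta_{-\e}$ describes a neighborhood of a matching sphere. To see this, thicken the path to a disk which meets $L$ in two points of opposite signs, and take annular neighborhoods of the circles. The critical point now has index three. Its descending sphere is given by $s_1=0$ and $z,w\in i\R$, and this is the matching sphere. This proves (2).
\end{proof}

As $\pi_2(SO(3))=0$, surgery on a $2$-sphere in a $5$-manifold involves no choice of framing.

\subsection{Framed surfaces}\label{framed}

Let $R$ be a compact surface with one boundary component and with a trivialization of $TR$. The framed mapping class group is the stabilizer, in the mapping class group of $R$, of the homotopy class of this framing relative to $\partial R$. A simple closed curve in $R$ is {\em admissible} if it is non-separating and has winding number zero.

\begin{theorem}[Calderon--Salter {\cite[Theorem B and \S2]{CS}}, Randal-Williams \cite{R2}]\label{CS}
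Suppose that $R$ has genus $h\geq5$.
\begin{enumerate}
\item There are $2h$ admissible curves, any two of which meet at most once, such that their intersection graph is a tree, $R$ retracts onto their union, and their Dehn twists generate the framed mapping class group.
\item This group acts transitively on the isotopy classes of admissible curves.
\item If $h\geq7$, its abelianization is $\Z/24$.
\end{enumerate}
\end{theorem}

We call a system of curves as in (1) a {\em basis} of $R$. Attaching disks to $R$ along a basis gives a contractible complex.

Let $P$ be a finite subset of a surface $\Sigma_0$. Replace a small disk around each $p\in P$ by a surface $S_p$ of genus five with one boundary component. We denote the result by $\Sigma_0^P$. It maps to $\Sigma_0$ by collapsing each $S_p$ to $p$. We will use two remarks, of which the first is a familiar device (see \cite{ABKP}).
\begin{itemize}
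\item[(H1)] A generically immersed graph in $\Sigma_0$ whose double points lie in $P$ lifts to an embedded graph in $\Sigma_0^P$. At each double point, one branch passes over a handle of $S_p$.
\item[(H2)] Suppose that $S_p$ is framed and that a simple closed curve crosses it in a single arc. By changing this arc we can change the winding number by any integer, and at the same time make the curve meet some simple closed curve of $S_p$ exactly once.
\end{itemize}
For (H2), note that a band sum of two disjoint curves of a basis of $S_p$ is non-separating and has winding number $\pm1$. Let the arc cross this band sum once, and apply powers of the Dehn twist along the band sum.

\section{\large Construction of a bordant fibration}

This section and the next two are devoted to the following theorem. By Proposition~\ref{necessary}, its hypotheses are necessary.

\begin{theorem}\label{precise}
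Let $M$ be a closed connected oriented $5$-manifold with $W_3(M)=0$. Let $F\in H_2(M;\Z)$ be a class of infinite order with $\langle w_2(M),F\rangle=0$. Then $M$ admits Lefschetz fibrations over $S^3$ of arbitrarily large genus whose fibers represent $F$, whose critical set is a single circle, and whose vanishing cycles are non-separating.
\end{theorem}

If $b_2(M)>0$, then twice any class of infinite order can serve as $F$. So the Main Theorem follows. We fix $F$ from now on.

\begin{definition}[prepared fibration]
An $M$-fibration $N\to S^3$ is prepared if
\begin{itemize}
\item[(a)] $N$ is bordant to $M$,
\item[(b)] $u$ induces an isomorphism on $\pi_1$ and sends the fiber class to $F$, and
\item[(c)] every vanishing cycle has a dual.
\end{itemize}
\end{definition}

\begin{proposition}\label{seed}
A prepared fibration exists.
\end{proposition}

We first recall the facts on moduli spaces which we need, and then prove a lemma on their fundamental groups. The proposition is proved in \S\ref{seedproof}.

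\subsection{The moduli space of surfaces}

Let $\theta\colon M\times\C P^\infty\to BO(2)$ classify $E\boxtimes\mathcal O(2)$. A $\theta$-surface is thus a surface $A$ with $u$, $\Lambda$ and an isomorphism $TA\cong u^*E\otimes\Lambda^2$. The sphere admits such a structure. Let $\cM$ be the moduli space of closed connected $\theta$-surfaces which contain a {\em fixed disk}, on which the structure is prescribed.

To {\em stabilize} a family in $\cM$ is to replace the fixed disk by a constant $\theta$-surface which contains a new fixed disk. This also applies to an $M$-fibration which contains a trivial bundle of fixed disks. Over a closed spin $3$-manifold $Y$ it does not change the bordism class of the total space. Indeed, the difference is the product of $Y$ with a surface, and $Y$ is a spin boundary.

A {\em formal fibration} over a manifold $Y$ is a proper smooth map $p\colon N\to Y$ with $u$, $\Lambda$ and a stable isomorphism
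$$TN\cong p^*TY\oplus(u^*E\otimes\Lambda^2).$$
By the Pontryagin--Thom construction, formal fibrations up to concordance correspond to homotopy classes of maps from $Y$ to $\Omega:=\Omega^\infty MT\theta$. The same holds relative to the boundary. In particular, there is a map $\cM\to\Omega$.

The following combines \cite[Theorems A and B]{GR}, which rest on \cite{GMTW}, with the acyclic form of the group completion theorem \cite{R1}. It needs no hypothesis on $\pi$.

\begin{theorem}[Galatius--Randal-Williams, Randal-Williams]\label{GRW}
The space $\cM$ is a homotopy commutative monoid under connected sum, and $\cM\to\Omega$ is its group completion up to a translation. If $\cM_\infty$ is the telescope of a cofinal sequence of stabilizations, then the induced map $\cM_\infty\to\Omega$ is acyclic.
\end{theorem}

Acyclic means that the homotopy fibers have the homology of a point. So the map is surjective on $\pi_1$ and its kernel there is perfect.

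\subsection{Commutators and Lefschetz loops}

Consider an $M$-fibration over $D^2$ which contains a trivial bundle of fixed disks and has one critical point, whose vanishing cycle has a dual. We call its boundary a {\em Lefschetz loop} in $\cM$. Inverses and conjugates of Lefschetz loops are again Lefschetz loops.

\begin{lemma}\label{commutator}
Every $A\in\cM$ has a stabilization $A^+$ such that each commutator in $\pi_1(\cM,A)$ becomes a product of Lefschetz loops in $\pi_1(\cM,A^+)$.
\end{lemma}

\begin{proof}
Let $A^\circ$ be the complement of the fixed disk, and let $p$ be the center of that disk. Choose a complex structure on $A$. Put $\Theta=\mathcal O(kp)$ with $k$ large, and let $\lambda$ be its canonical section. Take general sections $\sigma_0,\sigma_1$ of $\Theta^4$ with $\sigma_0$ close to $\lambda^4$. For large $\rho$, the equation
$$w^2=t\sigma_0(a)+\sigma_1(a),\qquad a\in A,\quad w\in\Theta^2_a,\quad |t|\leq\rho,$$
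defines a Lefschetz fibration over the $t$-disk whose fibers are double covers of $A$.

Its vertical line bundle is the pullback of $TA\otimes\Theta^{-2}$. So it is an $M$-fibration, with the pullbacks of $u$ and $\Lambda\otimes\Theta^{-1}$. A vanishing cycle is the preimage of an arc joining two branch points. The preimage of an arc from one of these to a third branch point is a dual. Over a zero of $\sigma_0$ there is a constant section, and we place the new fixed disks along it. Hence the boundary loop $\kappa$ is a product of Lefschetz loops.

For $|t|=\rho$, the preimage of $A^\circ$ consists of two sheets, on which $w/\lambda^2$ is close to $\pm\sqrt t$. In particular, the $\theta$-structure on each sheet is homotopic to that of $A^\circ$. So the first sheet exhibits the fiber $A^+$ over $t=\rho$ as a stabilization of $A$. The loop $\kappa$ exchanges the sheets. Any $g,h\in\pi_1(\cM,A)$ become loops supported in the first sheet, and $\kappa g\kappa^{-1}$ is supported in the second. Thus $\kappa g\kappa^{-1}$ commutes with $h$, and $[g,h]$ lies in the normal closure of $\kappa$.
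\end{proof}

\subsection{Construction of a prepared fibration}\label{seedproof}

\begin{proof}[Proof of Proposition~\ref{seed}]
{\em Step 1: one critical circle.}
Let $\gamma$ be a loop in $M$, to be specified in Step 2, and let $V=S^1\times D^2$. Take $A\in\cM$ containing a circle which is mapped to $\gamma$. The trivial bundle $V\times A$ has a section which depends only on $S^1$ and runs along this circle. Along this section, form the fiberwise connected sum with $S^1\times Z$. Here $Z\to D^2$ is the genus-one Lefschetz fibration with a single non-separating vanishing cycle. The vertical line bundle of $Z$ has a square root, so the result is an $M$-fibration over $V$. Its critical circle is mapped to $\gamma$.

We multiply it in $\cM$ by a family which depends only on $S^1$. By Theorem~\ref{GRW}, we can arrange in this way that the longitude of $\partial V$ is null-homotopic in $\Omega$.

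\medskip
{\em Step 2: a formal fibration over the rest of $S^3$.}
Write $S^3=V\cup V'$, where the longitude bounds a disk in the solid torus $V'$. The null-homotopy extends our fibration, as a formal fibration, over a neighborhood of this disk. We obtain a manifold $N_1$ over a $3$-ball. Put
$$N_2=(-N_1)\sqcup M,$$
with $\Lambda$ trivial on $M$. Then $N_1\cup N_2$ is bordant to $M$.

The virtual bundle $TN_2-u^*E\otimes\Lambda^2$ is spin. A framing of $S^3$ stably trivializes it on $-N_1$ away from the critical circle, and in particular on $\partial N_2$. Since $\pi_4(\mathrm{Spin})=0$, the only obstruction to extending the trivialization from $\partial N_2$ lies in
$$H^4(N_2,\partial N_2;\pi_3(\mathrm{Spin}))=H_1(N_2;\Z).$$
On a $3$-sphere linking the critical circle, the trivialization is given by the frame $(-w,z),(\bar z,\bar w)$ of $\C^2$. This frame generates $\pi_3(SU(2))\cong\pi_3(\mathrm{Spin})$. So the image of the obstruction in $H_1(M;\Z)$ is $\pm[\gamma]$ plus a class which depends only on $M$ and $E$. We choose $\gamma$ so that this image is zero.

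By interior surgeries on $0$- and $1$-spheres which respect $u$, $\Lambda$ and the spin structure, we make $N_2$ connected with $\pi_1(N_2)\cong\pi$. The image of the obstruction is unchanged, so the obstruction itself now vanishes. Map $N_2$ to the complementary ball of $S^3$ by any extension of the map on its boundary. Then $N_1\cup N_2\to S^3$ is an $M$-fibration over $V$ and a formal fibration over $V'$.

\medskip
{\em Step 3: an actual fibration over some $3$-manifold.}
We have a map $V'\to\Omega$ with a lift of $\partial V'$ to $\cM_\infty$. The homotopy pullback $\mathcal P\to V'$ of $\cM_\infty\to\Omega$ is acyclic. Hence it induces an isomorphism on spin bordism relative to $\partial V'$. So there is a connected spin $3$-manifold $Y'$ with boundary $\partial V'$ and a map $Y'\to\mathcal P$, such that $Y'\to V'$ is spin bordant to the identity relative to the boundary.

The map $Y'\to\cM_\infty$ lands in a finite stage of the telescope. After a stabilization we therefore get an $M$-fibration over $Y=V\cup Y'$. The formal fibration over the spin bordism shows that its total space is bordant to $M$.

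The homomorphism $\pi_1(Y')\to\pi_1(\Omega)$ factors through $\pi_1(V')$. This group is generated by the meridian of $V$, which is a Lefschetz loop. So, after a further stabilization, the image of each generator of $\pi_1(Y')$ in $\pi_1(\cM)$ is a power of this Lefschetz loop times a product of commutators. By Lemma~\ref{commutator}, we may assume that every loop in $Y'$ is mapped to a product of Lefschetz loops.

\medskip
{\em Step 4: the base becomes $S^3$.}
There is a spin bordism from $Y$ to $S^3$ which consists of $2$-handles attached along a link $J\subset Y'$ (see \cite[\S5.7]{GS}). By Lemma~\ref{moves}(1), any Lefschetz loop can be realized as the meridian of a new small unknot of critical values. We create such unknots and move $J$ by an isotopy of $Y$ so that it passes through them. In this way each component of $J$ becomes null-homotopic in $\cM$. The fibration then extends over the $2$-handles. We obtain an $M$-fibration over $S^3$ which satisfies (a) and (c) and still contains fixed disks.

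\medskip
{\em Step 5: the fiber class and the fundamental group.}
Every class on which $w_2(M)$ vanishes is represented by a $\theta$-surface. So we can stabilize until the fiber $\Sigma_0$ represents $F$ and $\pi_1(\Sigma_0)\to\pi$ is onto. The kernel is normally generated by finitely many generically immersed loops. Let $P$ consist of their double points and one more point on each loop.

Stabilize by $|P|$ surfaces of genus five on which $u$ is constant. Up to a homotopy of $u$, the new fiber is $\Sigma_0^P$. A trivialization of $\Lambda$ frames each $S_p$. By (H1) and (H2), the loops lift to even capped simple curves which have duals. We apply Lemma~\ref{moves}(1) to these curves and to a basis of each $S_p$. Then (b) holds as well.
\end{proof}

\section{\large Insertion of genus along a multisection}

In this section $f\colon N\to S^3$ is a prepared fibration of genus $g$, and $\zeta$ is a line bundle on $N$ whose degree on the fibers is $d\geq2g+3$.

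\subsection{Multisections}

We find a multisection by using fiberwise divisors, as in \cite{DS}.

\begin{lemma}\label{multisection}
There are a section $\sigma$ of $\zeta$, a section $v$ of $T_f$ along $B=\sigma^{-1}(0)$, and a tubular neighborhood $\bigsqcup U_j$ of a link in $S^3\setminus L$, with the following properties.
\begin{enumerate}
\item Over the complement of the $U_j$, the set $B$ misses the critical points, the zeros of $\sigma$ in each fiber are simple and positive, and $v\neq0$.
\item Over $U_j=S^1\times\{|\delta|\leq\e\}$ there is a trivial subbundle of disks, outside which the same holds. For a fiber coordinate $w$ and a frame $e$ of $\zeta$ on this subbundle, either
$$\sigma=(w^2-\delta)e,\ \ v=\partial_w,\qquad\text{or}\qquad \sigma=we,\ \ v=\delta\,\partial_w .$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $T$ be the preimage of a component of $L$, and let $C\subset T$ be the critical circle. The map $H_1(T\setminus C)\cong H^2(T,C)\to H^2(T)$ is onto. The vanishing cycle is non-separating, so $T\setminus C$ fibers over the circle with connected fibers. Hence $c_1(\zeta)|_T$ is dual to a closed braid of degree $d$ in $T\setminus C$. Thickening these braids, we obtain $\sigma$ over a thin neighborhood $\nu(L)$ of $L$.

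Over $S^3\setminus\nu(L)$, choose complex structures on the fibers and a fiberwise $\bar\partial$-operator on $\zeta$. We can do this so that $\sigma$ is fiberwise holomorphic over $\partial\nu(L)$. The fiberwise holomorphic sections form a vector bundle over $S^3\setminus\nu(L)$, and we extend $\sigma$ as a generic section of it.

Since $d-4>2g-2$, every effective divisor of degree at most four imposes independent conditions. So the sections with a triple zero or two double zeros have real codimension four, and $\sigma$ avoids them. A single double zero occurs transversely along a link. Near this link the Weierstrass preparation theorem gives $\sigma=(w^2-\delta)e$, where $\delta$ is a normal coordinate.

Put $v=\partial_w$ near the double zeros, and extend $v$ generically over the $3$-manifold $B$. Its zeros project to a link which is disjoint from $L$ and from the previous link. This gives the solid tori of the second kind.
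\end{proof}

\subsection{The insertion}

We fix the data of Lemma~\ref{multisection}.

\begin{proposition}\label{insertion}
For every $m\geq7$ there are a prepared fibration $N_m\to S^3$ of genus $g+md$ and a map $q\colon N_m\to N$ such that
$$u_m=u\circ q,\qquad \Lambda_m=q^*(\Lambda\otimes\zeta^{-m}).$$
\end{proposition}

\begin{proof}
{\em The fibration.}
Let $S$ be a surface of genus $m$ whose boundary collar is identified with that of a disk with coordinate $w$. Since $\chi(S)=1-2m$, the vector field $w^{2m}\partial_w$ extends to a framing of $S$. Its spin structure extends to the closed surface $\widehat S$ obtained by adding a disk. We choose the framing so that $\widehat S$ bounds a spin $3$-manifold $H$.

Over the complement of the $U_j$, the vector $v$ parametrizes a small disk in the fiber around each point of $B$. Replace each of these disks by $S$, and let $q$ collapse $S$ back to the disk. We define an isomorphism from the new vertical bundle to
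\begin{equation}\label{newvertical}
q^*(T_f\otimes\zeta^{-2m}).
\end{equation}
Outside the disks it is multiplication by $\sigma^{-2m}$. On a disk we can write $\sigma=we$. The frame $\partial_w\otimes e^{-2m}$ corresponds to $w^{2m}\partial_w$ near the boundary, so we can match it with the framing of $S$.

Over $\partial U_j$, the disks of Lemma~\ref{multisection}(2) have become surfaces $R_j$ of genus $2m$ or $m$. They form a bundle which does not depend on the $S^1$-coordinate. The frame $\partial_w\otimes e^{-2m}$ frames its fibers. Near $\partial R_j$, both the bundle and the framing extend over the $\delta$-disk. So the monodromy around the $\delta$-circle lies in the framed mapping class group of $R_j$.

By Theorem~\ref{CS}, this monodromy is a product of positive and negative Dehn twists along admissible curves. The product defines a Lefschetz fibration $Z_j\to D^2$ with fiber $R_j$, and we fill in with $S^1\times Z_j$. The map $q$ extends, because $D^2\times D^2$ is contractible. The framing extends to a trivialization of the vertical bundle of $Z_j$, because the vanishing cycles have winding number zero. There is no further obstruction, as the components of the space of framings relative to $\partial R_j$ are contractible. Thus we have an $M$-fibration with vertical bundle \eqref{newvertical}.

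\medskip
{\em The bordism class.}
Outside the replaced disks, $\sigma$ identifies the old structure with the new one. So the difference of the two bordism classes is represented by the union of the inserted part and the removed part. Over the part $B_0$ of $B$ outside the subbundles of Lemma~\ref{multisection}(2), this union is $\widehat S\times B_0$. Gluing in $H\times B_0$ gives a bordism from it to $\bigsqcup S^1\times Z_j'$. Here
$$Z_j'=Z_j\cup-(D^2\times D^2)\cup(H\times S^1)$$
is a closed spin $4$-manifold. The map from $S^1\times Z_j'$ to $M$ factors up to homotopy through $S^1$. Since $\Omega_5^{\mathrm{Spin}}(S^1)\cong\Omega_4^{\mathrm{Spin}}$, it is enough to make the signature of $Z_j'$ zero. This signature is a multiple of $16$ by Rokhlin's theorem.

By Theorem~\ref{CS}, the $24$th power of an admissible twist in $R_j$ is a product of commutators of words in admissible twists. So there is a relation among admissible twists with exponent sum $24$. After capping the fibers, it defines a Lefschetz fibration over $S^2$. The Chern class $c$ of its vertical bundle is dual to a multiple of a section of square zero. Hence $p_1=c^2-2\cdot24=-48$, and the signature is $-16$. We insert copies of this relation or its inverse in the word defining $Z_j$. By Novikov additivity, we can make the signature of $Z_j'$ zero. This gives (a).

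\medskip
Finally, we apply Lemma~\ref{moves}(1) to a basis of each copy of $S$ in one fiber. These curves have winding number zero, so $q$ and the formula for $\Lambda_m$ extend. Now $q$ is an isomorphism on $\pi_1$, and (b) holds. The old vanishing cycles keep their duals. The new ones have duals in $R_j$ or in $S$. So (c) holds.
\end{proof}

\begin{corollary}\label{balanced}
A balanced prepared fibration exists.
\end{corollary}

\begin{proof}
As $F$ has infinite order, there is a line bundle $X$ on $M$ of positive degree on $F$. We omit pullbacks from the notation. Starting from Proposition~\ref{seed}, apply Proposition~\ref{insertion} with $\zeta=\Lambda^{-1}\otimes X^{k}$ and $m=7$. Then apply it with $\zeta=\Lambda\otimes X^{l}$ and $m=8$, where $\Lambda$ is still the original bundle. Here $k$ and then $l$ are chosen large. The resulting line bundle is $X^{-7k-8l}$.
\end{proof}

\section{\large Matching spheres and surgery}

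\subsection{Rich fibrations}

For a space with a map to $M$, a tilde denotes the pullback of the universal covering of $M$. Relative homology groups of maps are defined by mapping cylinders.

Let $N\to S^3$ be prepared. An {\em end} is a critical point of $\wt N\to S^3$ together with an orientation of its vanishing cycle. Take a matching path, orient its circles, and lift them to $\wt N$. It then runs from one end to another, and it has a {\em class} in $H_2(\wt N)=\pi_2(N)$.

Sliding an endpoint along the critical set does not change the class, and reversing the path changes its sign. If one path arrives at the end from which another departs, we can join them and push the joint off $L$. This is possible because the local monodromy preserves the oriented vanishing cycle. The classes are then added. We say that two ends are {\em equivalent} if they are joined by a matching path of class zero.

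\begin{definition}[rich fibration]
A prepared fibration is rich if
\begin{itemize}
\item[(R1)] all ends are equivalent,
\item[(R2)] some two vanishing cycles in a fiber meet transversely in one point, and
\item[(R3)] every element of the kernel of $u_*\colon\pi_2(N)\to\pi_2(M)$ is a sum of classes of matching paths.
\end{itemize}
\end{definition}

Condition (R1) has two consequences. A sum of classes of matching paths is the class of a single matching path. Also, any lifted vanishing cycle can be carried to any other by parallel transport along a path in $S^3\setminus L$.

\subsection{Patches}

Suppose that the fibration is also balanced, and fix a regular fiber $\Sigma$.

\begin{definition}[patch]
A patch is a subsurface $R\subset\Sigma$ of genus at least five with one boundary component, together with a null-homotopy of $u|_R$. The null-homotopy frames $R$ and caps all curves in $R$. A thimble {\em belongs} to $R$ if, up to isotopy, its boundary is an admissible curve in $R$, and the thimble gives the same cap as $R$ up to homotopy.
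\end{definition}

To {\em install} an admissible curve of a patch is to apply Lemma~\ref{moves}(1) to it near $\Sigma$. To install a patch is to install the curves of a basis. Different curves are installed over disjoint balls, so they may intersect in $\Sigma$. The fibration remains prepared. For an installed patch $R$, the union $C_R$ of $R$ and the thimbles of its basis is contractible.

\begin{lemma}\label{patch}
Let $R$ be an installed patch, and fix a lift of it to $\wt N$.
\begin{enumerate}
\item If a thimble $\Delta$ belongs to $R$, then $\Delta$ and a disk in $C_R$ form a sphere which represents the class of a matching path and is null-homotopic in $M$.
\item The ends of the lifts of all thimbles belonging to $R$, with either orientation, are equivalent.
\end{enumerate}
\end{lemma}

\begin{proof}
Thicken the paths of the basis thimbles to a disk transverse to $L$. Over this disk there is a subfibration with fiber $R$, and it retracts onto $C_R$. By Theorem~\ref{CS}, its monodromy acts transitively on admissible curves. So every admissible curve bounds a thimble in this subfibration which ends at the critical point of the first basis thimble. Applying this to $\partial\Delta$ gives the matching path in (1). Its sphere is null-homotopic in $M$, since all the caps involved come from one null-homotopy of $u|_R$.

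For (2), transitivity gives an admissible curve which meets $\partial\Delta$ once. Let $\Delta'$ be a thimble for this curve as above. Thicken the paths of $\Delta$ and $\Delta'$, in general position, to a disk. Over this disk there is a subfibration whose fiber is a one-holed torus and whose total space is a $4$-ball. Its monodromy carries $\partial\Delta$ to $\partial\Delta'$ with any prescribed orientations. The resulting matching spheres lie in the ball, so their classes are zero.
\end{proof}

\subsection{Construction of a rich fibration}

\begin{proposition}\label{rich}
There are rich fibrations of arbitrarily large genus.
\end{proposition}

\begin{proof}
Let $N_0\to S^3$ be balanced and prepared, with fiber $\Sigma_0$ and map $u_0$. Fix the data of Lemma~\ref{multisection} for a line bundle $\zeta$ pulled back from $M$. We will apply Proposition~\ref{insertion} with a large multiple $m$ of five, and the result $N$ is again balanced. It is essential that all the choices in Steps 1 and 2 are made before $m$.

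\medskip
{\em Step 1: the spheres to be realized.}
Put the union of the critical link and the cores of the $U_j$ in bridge position. Choose a distinguished system of paths to the bridges on one side, starting at the base point under $\Sigma_0$. The paths to the critical link give a skeleton of $N_0$. Transporting in the complement of $B$, we get its vanishing cycles $c_1,\dots,c_r$ as curves in $\Sigma_0\setminus B$.

For every $m$, these paths and the births in Proposition~\ref{insertion} also give a skeleton of $N$. Its thimbles are of two kinds. Those of the first kind have boundaries $c_i$ and their old caps. Each of the others belongs to a patch $q^{-1}(D)$, where $D\subset\Sigma_0$ is a disk and the null-homotopy comes from contracting $D$. We call such patches {\em disk patches}.

Choose a capped dual $c_i^*$ of each $c_i$, and a point $p_0\in\Sigma_0\cap B$. Let $A_i\subset\Sigma_0$ be a one-holed torus which retracts onto $c_i\cup c_i^*$ and contains $p_0$ in its interior. The two caps give a null-homotopy of $u_0|_{A_i}$. Let $K_0$ be the complex obtained by attaching disks to $\Sigma_0$ along all the $c_i$ and $c_i^*$, and map it to $M$ by the caps.

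The map $u_0$ has degree one and is an isomorphism on $\pi_1$, so it is onto on $\pi_2$. Hence $K_0\to M$ is $2$-connected. Therefore $H_3(\wt M,\wt K_0)=\pi_3(M,K_0)$ is a finitely generated $\Z[\pi]$-module. We represent its generators by finitely many maps $\alpha\colon S^2\to K_0$ with null-homotopies in $M$. Note the exact sequence
\begin{equation}\label{triple}
H_3(\wt M,\wt K_0)\to H_2(\wt K_0,\wt\Sigma_0)=\bigoplus_i\Z[\pi]\otimes H_1(A_i)\to H_2(\wt M,\wt\Sigma_0).
\end{equation}

\medskip
{\em Step 2: a graph for each sphere.}
We may assume that $\alpha$ maps some disjoint disks of $S^2$ onto attached disks of $K_0$ by their characteristic maps, and maps the complement $\Pi$ to $\Sigma_0$. Triangulate $\Pi$ so finely that each triangle is mapped into an open disk of $\Sigma_0$. Perturb $\alpha$ so that the $1$-skeleton $\Gamma_\alpha$ is generically immersed. The immersion thickens $\Gamma_\alpha$ to a ribbon surface.

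If this surface has several boundary components, then some edge has different components on its two sides. Add to $\Gamma_\alpha$ a small circle which crosses this edge twice, once at a new vertex and once at a double point. This joins the two components. By repeating this, we make the boundary connected.

We call the boundaries of the triangles, the components of $\partial\Pi$, and the small circles the {\em elementary loops}. They generate $H_1(\Gamma_\alpha)$, and each of them is mapped into a disk or into some $A_i$. The null-homotopy of $\alpha$, together with the small disks, gives a null-homotopy of $\Gamma_\alpha\to M$. On each elementary loop it gives the same cap as the corresponding disk or $A_i$.

\medskip
{\em Step 3: the patches.}
Now choose $m$ so that $md/5$ exceeds the total number of vertices and double points of the graphs $\Gamma_\alpha$. The fiber of $N$ can be written as $\Sigma=\Sigma_0^P$. Here $P$ consists of $m/5$ points near each point of $\Sigma_0\cap B$, and $p_0\in P$. Let $q_0\colon\Sigma\to\Sigma_0$ be the collapse of the $S_p$.

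Choose a generic isotopy $\psi_t$ of $\Sigma_0$ which fixes $p_0$ and brings points of $P$ to all these vertices and double points. The other points of $P$ are to end off the graphs. Put $q_t=\psi_t\circ q_0$. On $\Sigma$, the map $u$ is homotopic to each $u_0\circ q_t$. We install the following patches and curves.
\begin{itemize}
\item[(i)] All the $S_p$, and the disk patches of Step 1.
\item[(ii)] Further disk patches, chosen so that any two points of $\wt P\subset\wt\Sigma_0$ are connected by a chain of lifted disks in which consecutive disks share a point of $\wt P$. Finitely many suffice, because $\pi$ is finitely generated and $\pi_1(\Sigma_0)\to\pi$ is onto.
\item[(iii)] The patches $q_t^{-1}(A_i)$, for those $t$ for which $\partial A_i$ misses $\psi_t(P)$. They all contain $S_{p_0}$. Up to isotopy they form a finite sequence, and of any two consecutive ones, one contains the other.
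\item[(iv)] For each $\alpha$, the union $R_\alpha$ of the $S_p$ at the vertices of $\Gamma_\alpha$ and of strips along the edges, which are lifted through $q_1$ by (H1). It is a patch by Step 2.
\item[(v)] For each elementary loop, the preimage under $q_1$ of the disk or the $A_i$ which contains it, and a simple lift of the loop to $R_\alpha$. The lift lies in both patches, and they give it the same cap. We apply (H2) at one of its vertices, so that it is admissible in both.
\end{itemize}

We keep the name $N$ for the result. Let $K$ be the skeleton which consists of the skeleton in Step 1 and all the new thimbles. Each thimble of $K$ belongs to an installed patch. Each patch contains some $S_p$, and the basis thimbles of this $S_p$ belong to it. So (R1) follows from Lemma~\ref{patch}(2) and (ii). Any basis shows (R2).

\medskip
{\em Step 4: the relations among thimbles.}
The module $\mathcal T=H_2(\wt K,\wt\Sigma)$ is freely generated over $\Z[\pi]$ by the thimbles of $K$. For a lift of an installed patch $R$, let $t_R\colon H_1(R)\to\mathcal T$ send each basis curve to its thimble. Let $\mathcal T'\subset\mathcal T$ be generated by the elements
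\begin{equation}\label{relation}
\Delta-t_R(\partial\Delta),
\end{equation}
where $\Delta$ is a lifted thimble of $K$ which belongs to the lifted patch $R$. Put $Q=\mathcal T/\mathcal T'$. We claim that the natural map
$$Q\to H_2(\wt M,\wt\Sigma)$$
is injective.

As maps to $Q$, the $t_R$ are compatible with inclusions of patches, since the basis thimbles of the smaller patch belong to the larger one. Let $Q_P\subset Q$ be generated by the images of the $t_{S_p}$. Modulo $Q_P$, the map $t_R$ vanishes for every disk patch. For $R=q_t^{-1}(A_i)$ it factors through $H_1(A_i)$, and by (iii) the resulting map does not depend on $t$. Thus we obtain a homomorphism
$$\bar t\colon H_2(\wt K_0,\wt\Sigma_0)\to Q/Q_P .$$

Modulo $Q_P$, the map $t_{R_\alpha}$ factors through $H_1(\Gamma_\alpha)$. By (v), it vanishes on the boundaries of triangles and on the small circles, and it agrees with $\bar t$ on the components of $\partial\Pi$. This shows first that $\bar t$ is onto. Moreover, $\partial\Pi$ is the sum of the boundaries of the triangles. So $\bar t$ kills the image of each $\alpha$ in $H_2(\wt K_0,\wt\Sigma_0)$.

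The composition of $\bar t$ with the natural map $Q/Q_P\to H_2(\wt M,\wt\Sigma_0)$ is the second map in \eqref{triple}. By exactness, $Q/Q_P\to H_2(\wt M,\wt\Sigma_0)$ is injective. Hence an element of $Q$ which vanishes in $H_2(\wt M,\wt\Sigma)$ lies in $Q_P$. Its boundary in $H_1(\wt\Sigma)$ vanishes too. The direct sum of the groups $H_1(S_p)$, over all $p\in\wt P$, injects into $H_1(\wt\Sigma)$. So the element is zero, and the claim is proved.

\medskip
{\em Step 5: proof of {\rm (R3)}.}
An element of the kernel of $u_*$ comes from some $x\in H_2(\wt K)$. By the claim, the image of $x$ in $\mathcal T$ lies in $\mathcal T'$. Each element \eqref{relation} is the image of a sphere as in Lemma~\ref{patch}(1). After subtracting such spheres from $x$, we are left with an element of $H_2(\wt\Sigma)$ which vanishes in $H_2(\wt M)$. If $\pi$ is infinite, then $H_2(\wt\Sigma)=0$. If $\pi$ is finite, then $H_2(\wt\Sigma)$ injects into $H_2(\wt M)$, because $F$ has infinite order. In both cases the remainder is zero.
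\end{proof}

\subsection{Surgery}

The next lemma is a standard piece of modified surgery \cite{K}.

\begin{lemma}\label{handles}
If $N\to S^3$ is prepared, then there is a bordism from $N$ to $M$ which consists only of $3$-handles.
\end{lemma}

\begin{proof}
Take any bordism $W$. By interior surgeries below the middle dimension, we make $u\colon W\to M$ three-connected. Both $M\to M$ and $N\to M$ are isomorphisms on $\pi_1$ and onto on $\pi_2$. So $(W,M)$ and $(W,N)$ are $2$-connected. By \cite{W}, $W$ is built on $M$ from handles of index at least three. Hence it is built on $N$ from handles of index at most three. After cancelling the $0$-handles and trading the $1$-handles for $3$-handles, only the indices two and three occur.

The boundary map $C_3\to C_2$ over $\Z[\pi]$ is onto. Connected sum with copies of $S^3\times S^3$ adds as many zero columns to its matrix as we like. By handle slides we turn some of the new columns into the standard basis of $C_2$, and then clear all the other columns. The $2$-handles are now cancelled as in the proof of the $s$-cobordism theorem.
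\end{proof}

\begin{proposition}\label{isotopy}
Let $N\to S^3$ be rich. Every link of $2$-spheres in $N$ whose components are null-homotopic in $M$ is isotopic to a link of matching spheres over disjoint embedded matching paths.
\end{proposition}

\begin{proof}
By (R1) and (R3), each component is homotopic to a matching sphere. By general position, the paths are embedded and disjoint. The track of a generic homotopy is a union of immersed cylinders $S^2\times[0,1]$ in $N\times[0,1]$, with finitely many transverse double points. Each double point has a sign, and determines a pair of lifted cylinders up to deck transformations.

We prolong the homotopy so as to create a partner for each double point. Consider the two lifted matching spheres in which the two lifted cylinders terminate, and choose a circle on each. By (R1) and (R2), these circles can be transported along paths in $S^3\setminus L$ to a common fiber, so that they intersect there and their projections to $N$ meet transversely in one point. Push the matching paths along these two paths by finger moves, and let the fingertips pass through each other at the common point. This creates exactly one double point, with the given pair of lifts. Its sign is reversed by giving one finger a half twist, so we can choose it. The same construction applies when the two lifted spheres cover the same sphere.

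The double points now cancel in pairs over $\Z[\pi]$. The cylinders are simply connected and $N\times[0,1]$ has dimension six, so the Whitney trick removes the double points. Thus the given link is concordant to a link of matching spheres over disjoint embedded paths. In codimension three, concordance implies isotopy \cite{H}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{precise}]
Take a rich fibration $N\to S^3$ of large genus, and a bordism $W$ as in Lemma~\ref{handles}. The attaching spheres of the $3$-handles are null-homotopic in $M$. By Proposition~\ref{isotopy}, we may assume that they are matching spheres over disjoint embedded paths. Lemma~\ref{moves}(2) then gives a Lefschetz fibration $M\to S^3$ of the same genus. Its vanishing cycles are non-separating. Its fiber is homologous in $W$ to the fiber of $N$, so it represents $F$.

It remains to connect the critical link. We use an analogue of the move by which Montesinos \cite{Mo} connects branch sets. Each component of the new link contains a part of the old link. By (R1) and (R2), any two components are therefore joined by an arc along which their vanishing cycles meet in one point. Choose disjoint arcs of this kind which avoid the bands and connect the components in a tree.

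A neighborhood of such an arc is $D^2\times[0,1]$, where $D^2$ meets the link in two points of the same sign. The two Dehn twists satisfy the braid relation. So the cube of the half twist of $D^2$ lifts to an automorphism of the fibration over $D^2$. This lift is the identity over $\partial D^2$. It acts trivially on the fibers outside the subfibration by one-holed tori, whose total space is a $4$-ball.

Cut $M$ along the preimage of $D^2$ and reglue by this automorphism. The link acquires three half twists, so the two components are joined. As a diffeomorphism, the automorphism is isotopic relative to the boundary to one supported in a $4$-ball. So the total space changes by connected sum with a homotopy $5$-sphere, and every such sphere is standard \cite{KM}. Doing this for all the arcs completes the proof.
\end{proof}

Together with Proposition~\ref{necessary}, the theorem gives the following.

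\begin{corollary}\label{anygenus}
A closed connected oriented $5$-manifold $M$ with non-cyclic fundamental group admits a Lefschetz fibration over $S^3$ if and only if $W_3(M)=0$ and $b_2(M)>0$.
\end{corollary}

\section{\large Foliated Lefschetz fibrations}

Consider a $5$-manifold and a $3$-manifold, each with a codimension-one foliation. Following Presas (see \cite[\S5.2]{KKMM}), a foliation preserving map between them is called a {\em foliated Lefschetz fibration} if it has three properties. It is transverse to the foliation of the target. It restricts to Lefschetz fibrations between leaves, with only positive critical points. Finally, its critical set is a closed curve or link transverse to the leaves.

\begin{theorem}[Foliated Lefschetz Fibration]\label{foliated}
Let $M$ be a closed connected almost contact $5$-manifold with $b_2(M)>0$.
\begin{enumerate}
\item $M$ has an open book decomposition whose binding is a surface bundle over the circle, and whose pages carry an $S^1$-family of Lefschetz fibrations over the disk with closed fibers and positive critical points.
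\item $M$ has a codimension-one foliation with exactly one compact leaf which admits a foliated Lefschetz fibration over the Reeb foliation.
\end{enumerate}
In both cases the critical points form a single circle.
\end{theorem}

\begin{proof}
Take $f\colon M\to S^3$ from Theorem~\ref{precise}, and orient the knot $L$ as in \S\ref{basic}. In a positively oriented chart, a surface positively transverse to $L$ is a graph $s=s(\xi)$ over the complex coordinate $\xi$. Its preimage is parametrized by $(z,w)$, and $f$ restricts to $\xi=z^2+w^2$ with the correct orientations.

By Alexander's theorem, we can compose $f$ with a diffeomorphism of $S^3$ so that $L$ is a closed braid, positively transverse to the pages of the trivial open book. Pulling back this open book gives (1). We can also place the braid near the core of a Reeb component, where the leaves are meridian disks. Pulling back the Reeb foliation gives (2). The only compact leaf is the preimage of the torus leaf.
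\end{proof}

The class $-c_1(T_f)$ is positive on the fibers, and all singular fibers are irreducible. So the foliated form of Gompf's construction (see \cite[\S5.2]{KKMM} and \cite{V}) makes this foliation leafwise symplectic. In this sense it is a counterpart on $M$ of Mitsumatsu's symplectic foliation of $S^5$ \cite{Mi}. For other constructions on simply connected $5$-manifolds, see \cite{GT}.

\begin{thebibliography}{KKMM}

\bibitem[ABKP]{ABKP} J. Amor\'os, F. Bogomolov, L. Katzarkov and T. Pantev, {\em Symplectic Lefschetz fibrations with arbitrary fundamental groups}, with an appendix by I. Smith, J. Differential Geom. {\bf 54} (2000).

\bibitem[AMP]{AMP} D. Auroux, V. Mu\~noz and F. Presas, {\em Lagrangian submanifolds and Lefschetz pencils}, J. Symplectic Geom. {\bf 3} (2005).

\bibitem[BCS]{BCS} J. Bowden, D. Crowley and A. Stipsicz, {\em The topology of Stein fillable manifolds in high dimensions I}, Proc. London Math. Soc. {\bf 109} (2014).

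\bibitem[CS]{CS} A. Calderon and N. Salter, {\em Framed mapping class groups and the monodromy of strata of Abelian differentials}, J. Eur. Math. Soc. {\bf 25} (2023); arXiv:2002.02472.

\bibitem[D]{D} S. K. Donaldson, {\em Lefschetz pencils on symplectic manifolds}, J. Differential Geom. {\bf 53} (1999).

\bibitem[DS]{DS} S. K. Donaldson and I. Smith, {\em Lefschetz pencils and the canonical class for symplectic four-manifolds}, Topology {\bf 42} (2003).

\bibitem[GMTW]{GMTW} S. Galatius, I. Madsen, U. Tillmann and M. Weiss, {\em The homotopy type of the cobordism category}, Acta Math. {\bf 202} (2009).

\bibitem[GR]{GR} S. Galatius and O. Randal-Williams, {\em Monoids of moduli spaces of manifolds}, Geom. Topol. {\bf 14} (2010); arXiv:0905.2855.

\bibitem[GT]{GT} F. Gironella and L. Toussaint, {\em Existence of conformal symplectic foliations on closed manifolds}, arXiv:2111.00550.

\bibitem[GS]{GS} R. Gompf and A. Stipsicz, {\em $4$-Manifolds and Kirby Calculus}, Grad. Stud. Math. {\bf 20}, Amer. Math. Soc., 1999.

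\bibitem[H]{H} J. F. P. Hudson, {\em Concordance, isotopy, and diffeotopy}, Ann. of Math. {\bf 91} (1970).

\bibitem[I]{I} K. Iwakura, {\em Lefschetz fibrations from $5$-manifolds to $3$-manifolds}, arXiv:2612.05876.

\bibitem[KKMM]{KKMM} N. Kasuya, H. Kodama, Y. Mitsumatsu and A. Mori, {\em Lefschetz fibrations on the Milnor fibers of cusp and simple elliptic singularities}, arXiv:2111.00749.

\bibitem[KM]{KM} M. Kervaire and J. Milnor, {\em Groups of homotopy spheres I}, Ann. of Math. {\bf 77} (1963).

\bibitem[K]{K} M. Kreck, {\em Surgery and duality}, Ann. of Math. {\bf 149} (1999).

\bibitem[MW]{MW} I. Madsen and M. Weiss, {\em The stable moduli space of Riemann surfaces: Mumford's conjecture}, Ann. of Math. {\bf 165} (2007).

\bibitem[Mi]{Mi} Y. Mitsumatsu, {\em Leafwise symplectic structures on Lawson's foliation}, J. Symplectic Geom. {\bf 16} (2018); arXiv:1101.2319.

\bibitem[Mo]{Mo} J. M. Montesinos, {\em Three-manifolds as $3$-fold branched covers of $S^3$}, Quart. J. Math. Oxford {\bf 27} (1976).

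\bibitem[R1]{R1} O. Randal-Williams, {\em ``Group-completion'', local coefficient systems, and perfection}, Q. J. Math. {\bf 64} (2013).

\bibitem[R2]{R2} O. Randal-Williams, {\em Homology of the moduli spaces and mapping class groups of framed, $r$-Spin and Pin surfaces}, J. Topol. {\bf 7} (2014); arXiv:1001.5366.

\bibitem[V]{V} S. Venugopalan, {\em Novikov's theorem in higher dimensions?}, arXiv:1907.05876.

\bibitem[W]{W} C. T. C. Wall, {\em Geometrical connectivity I}, J. London Math. Soc. (2) {\bf 3} (1971).

\bibitem[Z]{Z} D. Zuddas, {\em Universal Lefschetz fibrations and Lefschetz cobordisms}, arXiv:1403.2203.

\end{thebibliography}

\end{document}
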